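\documentclass[12pt,letterpaper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}
\newtheorem*{lemC}{Lemma C}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\genus}{genus}

\begin{document}

\title[Removable singularities]{Removable singularities of embedded minimal surfaces: shells and a sharp cone condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gulliver and Lawson conjectured that a minimal surface properly embedded in a punctured ball of $\R^3$ extends smoothly across the puncture. We prove this when the genus is bounded on one sequence of shells $\{r_j<|x|<Kr_j\}$ with $r_j\to0$ and $K>e^\pi$. We also prove it when the genus grows at most logarithmically outside a circular cone of opening less than $\pi$. Off the shells, or inside the cone, the surface may be any stationary integral varifold, and in this form the bound on the opening is sharp.
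\vskip .1 truein
\noindent {\bf keywords.} minimal surface, removable singularity, genus, stationary varifold
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be the open unit ball of $\R^3$, and let $M$ be a minimal surface properly embedded in $B\setminus\{0\}$. The origin is called \emph{removable} if the closure of $M$ in $B$ is a smooth embedded surface. The isolated singularities conjecture of Gulliver and Lawson (see \cite{GL}, \cite{MP}) asserts that this is always so. What has to be excluded is an infinite sequence of handles accumulating at the origin, and we shall study where such handles could lie.

For graphs, removability is a theorem of Bers \cite{Bers}. The next result combines the work of Gulliver and Lawson \cite{GL} with that of Choi and Schoen \cite{CS}.

\begin{thmA}
The origin is removable if $M$ is stable, or if $M$ has finite total curvature.
\end{thmA}

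The same is true for finite genus (see \cite{MP}). The most general criterion known to us is due to Meeks, P\'erez and Ros \cite{MPR}, who prove it for minimal laminations as well. Here $A$ denotes the second fundamental form.

\begin{thmB}
The origin is removable if $|x|\,|A(x)|$ is bounded on $M$.
\end{thmB}

Each of these hypotheses controls $M$ at every small scale and in every direction. We shall show that a sequence of scales is enough, and also that a little more than half of the directions is enough.

The uncontrolled part need not be smooth, so we state the results for a stationary integral $2$-varifold $V$ in $B$ with $0\in\spt V$. We say that $V$ is \emph{embedded} in an open set if it coincides there with a smooth properly embedded surface $M$ of multiplicity one. The genus of a noncompact surface is the supremum of the genera of its compact subsurfaces, summed over components.

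\begin{thm}\label{thm:shell}
Let $K>e^\pi$ and $r_j\to0$. Suppose that $V$ is embedded in each shell $\{r_j<|x|<Kr_j\}$, with genus bounded independently of $j$. Then $V$ is embedded in a neighborhood of $0$.
\end{thm}

The radii $r_j$ may be arbitrarily sparse. For the second result, fix a unit vector $e$, let $\alpha(x)$ be the angle between $x$ and $e$, and put
$$
C_\omega=\{x:\alpha(x)\le\omega\}\cup\{0\}.
$$

\begin{thm}\label{thm:cone}
Let $0\le\omega<\pi/2$. Suppose that $V$ is embedded in $B\setminus C_\omega$, and that the corresponding surface $M\subset B\setminus C_\omega$ satisfies
\begin{equation}\label{eq:log}
\liminf_{r\to0}\frac{\genus\big(M\cap\{r<|x|<1/2\}\big)}{\log(1/r)}<\infty .
\end{equation}
Then $V$ is embedded in a neighborhood of $0$.
\end{thm}

The bound on $\omega$ is sharp. Two planes crossing along a line through $0$ orthogonal to $e$ form a stationary varifold which is embedded, with genus zero, outside $C_{\pi/2}$.

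A minimal surface properly embedded in $B\setminus\{0\}$ is a stationary varifold in $B$, as we recall in \S2. Hence we have the following.

\begin{cor}\label{cor}
Let $M$ be a minimal surface properly embedded in $B\setminus\{0\}$, and suppose that the origin is not removable. Then for every $K>e^\pi$, every $e$ and every $\omega<\pi/2$, both
$$
\genus\big(M\cap\{r<|x|<Kr\}\big)\quad\text{and}\quad
\frac{\genus\big((M\setminus C_\omega)\cap\{r<|x|<1/2\}\big)}{\log(1/r)}
$$
tend to infinity as $r\to0$.
\end{cor}

The genus enters the proofs only through a bound for $\int|A|^2$, so all three statements hold with this integral in place of the genus. In that form either theorem contains Theorem B for properly embedded surfaces. We do not prove the full conjecture: the case left open is that in which handles accumulate at every scale and from every side, as in Corollary \ref{cor}.

Both proofs use the separation between nearly parallel sheets, which is positive and asymptotically harmonic. Harnack estimates for this function are a basic tool in \cite{CM}. For Theorem \ref{thm:shell} we combine them with a linearization of the monotonicity formula, in the manner of Hardt and Simon \cite{HS}, \cite{Simon93}, carried out about a curved surface. For Theorem \ref{thm:cone} we compare with $r^{\pi/\lambda}$ in a sector of opening $\lambda>\pi$ and use a barrier in the remaining convex region. This division is used for the growth of minimal graphs in \cite{Weitsman}.

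\section{Preliminaries}

We refer to \cite{Simon83} for the monotonicity formula, tangent cones and the constancy theorem, and to \cite{GT} for elliptic estimates. Let $\Theta\ge1$ be the density of $V$ at $0$. By monotonicity there is a constant $\Lambda$ with
\begin{equation}\label{eq:area}
\|V\|(B_\rho(x))\le\Lambda\rho^2\qquad(|x|\le1/4,\ \rho\le1/4).
\end{equation}
If $r_j\to0$, a subsequence of the dilations $V/r_j$ converges to a stationary integral cone of density $\Theta$, and the supports converge locally in the Hausdorff sense.

Suppose for the moment that $M$ is minimal and properly embedded in $B\setminus\{0\}$, and put $F(r)=\int_{M\cap\p B_r}|x^\top|$. Since $\dv_M(x/|x|^2)\ge0$, the ratio $F(r)/r^2$ is nondecreasing. Since $\dv_Mx=2$, the area of $M\cap B_r$ is $F(r)/2=O(r^2)$. Cutting off a vector field in $B_r$ therefore changes its first variation by $O(r)$, and $M$ is stationary in $B$. Thus Corollary \ref{cor} follows from the two theorems.

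We need three known results. The first is from \cite{Allard}.

\begin{lemA}
\emph{(i)} If $\Theta=1$, then $V$ is embedded in a neighborhood of $0$.

\emph{(ii)} A sequence of integral varifolds with locally bounded mass and first variation has a subsequence converging to an integral varifold.
\end{lemA}

The second is the maximum principle of \cite{SW} and \cite{White}.

\begin{lemB}
Suppose that near a point $x$ of a smooth surface $S$, the support of a stationary $2$-varifold contains $x$ and lies on one closed side of $S$. Then the mean curvature vector of $S$ at $x$ does not point strictly to that side. If $S$ is minimal, the support contains a neighborhood of $x$ in $S$.
\end{lemB}

The third is the curvature estimate of \cite{CS}, with its usual consequence.

\begin{lemC}
\emph{(i)} There is $\e_0>0$ such that if $M$ is minimal and properly embedded in $B_\rho(y)$, $y\in M$ and $|A(y)|\ge1/\rho$, then $\int_M|A|^2\ge\e_0$.

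\emph{(ii)} Let $M_j$ be minimal and properly embedded in an open set $\Omega$, with locally uniform bounds on area and on $\int|A|^2$. Then there is a locally finite set $Z\subset\Omega$ such that in $\Omega\setminus Z$ a subsequence converges smoothly, with finite multiplicity, to a properly embedded minimal surface.
\end{lemC}

The next lemma is a form of Ilmanen's local Gauss--Bonnet estimate \cite{Ilmanen}. We include the proof.

\begin{lemma}\label{lem:GB}
If $M$ is minimal and properly embedded in $B_4$, with genus $g$ and area at most $a$, then $\int_{M\cap B_1}|A|^2\le C(g+a)$ for an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $\eta=(4-|x|^2)_+$. For a regular value $t\in(0,4)$, suppose that $M_t=M\cap\{\eta\ge t\}$ has $c$ components, $b$ boundary curves and genus $g_t$. Since $|x|^2$ is subharmonic, each component of $M\setminus M_t$ adjacent to $M_t$ contains a point with $|x|=3$, and so has area at least $\pi$. The number $m$ of these components is thus at most $a/\pi$. The graph whose vertices are these $c+m$ pieces and whose edges are the $b$ curves has at least $b-c-m$ independent cycles. Hence $g\ge g_t+b-c-m$, and
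$$
-\chi(M_t)=2g_t+b-2c\le2g+a/\pi .
$$
The geodesic curvature of $\p M_t$ is at most $(2+4|A|)/|\nabla\eta|$. We multiply the Gauss--Bonnet formula for $M_t$ by $2t$ and integrate in $t$, obtaining
$$
\frac12\int_M\eta^2|A|^2\le32\pi(2g+a/\pi)+\int_M2\eta\,(2+4|A|).
$$
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

Finally we identify the tangent cone at scales where the curvature is controlled.

\begin{lemma}\label{lem:plane}
Let $\Omega$ be a shell $\{a<|x|<b\}$, or the part of a shell where $\alpha>\omega_1$, with $0<\omega_1<\pi/2$. Suppose that $r_j\to0$ and that $V/r_j$ is embedded in $\Omega$, with locally uniform bounds on $\int|A|^2$. Then $\Theta$ is an integer $Q$, and a subsequence converges to a plane $P$ with multiplicity $Q$.
\end{lemma}

\begin{proof}
Let $T$ be a limit cone. By Lemma C, $\spt T$ is smooth and embedded in $\Omega\setminus Z$, and hence in the whole open cone over $\Omega$. In that cone its link is a disjoint union of great circles, or of their intersections with $\{\alpha>\omega_1\}$. Two great circles always meet at a point with $\alpha\ge\pi/2$, so at most one circle occurs. Let $P$ be its plane, or any plane through $0$ if there is none. By the constancy theorem it suffices to show that $\spt T\subset P$. If $\Omega$ is a full shell, we already know this.

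Otherwise, suppose that $\spt T$ meets $\{x\cdot n>0\}$, where $n$ is a unit normal to $P$. Let $E$ be the closure of the part of the link in this half space. Then $E\subset C_{\omega_1}$. The continuous function
$$
\mu(t)=\min_{x\in E}\,x\cdot(e-tn)
$$
is at least $\cos\omega_1$ at $t=0$ and is negative for large $t$. Choose $t>0$ with $\mu(t)=\frac12\cos\omega_1$. The minimum is then attained at a point with $x\cdot n>0$. Near this point $\spt T$ lies in the convex circular cone $\{x\cdot(e-tn)\ge\mu(t)|x|\}$ and touches its boundary. This cone is not a ray, since it carries positive area. Its boundary has mean curvature pointing strictly inward, contrary to Lemma B.
\end{proof}

In the situation of Lemma \ref{lem:plane} we use coordinates $x=(y,x_3)$ with $P=\{x_3=0\}$, and polar coordinates $(r,\theta)$ in $P$. Over any compact subset of $(P\cap\Omega)\setminus Z$, and for large $j$, the surface consists of $Q$ graphs
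\begin{equation}\label{eq:sheets}
u_1<u_2<\dots<u_Q,
\end{equation}
which tend smoothly to $0$. We suppress their dependence on $j$. Each difference $u_i-u_k$ with $i>k$ is a positive solution of a linear elliptic equation whose coefficients tend smoothly to those of the Laplacian. By Harnack's inequality, any sequence of positive multiples of it has a subsequence which tends, locally uniformly in $(P\cap\Omega)\setminus Z$, either to $+\infty$ or to a nonnegative harmonic function. In the second case the convergence is smooth.

\section{Proof of Theorem \ref{thm:shell}}

\begin{proof}
By Lemma A we may suppose that $\Theta>1$ and seek a contradiction. Put $V_j=V/(r_j\sqrt K)$ and $\Omega=\{K^{-1/2}<|x|<K^{1/2}\}$. By \eqref{eq:area} and Lemmas \ref{lem:GB} and \ref{lem:plane}, we may assume that $V_j\to QP$, with $Q=\Theta\ge2$ and sheets \eqref{eq:sheets}. We pass to further subsequences without comment.

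\medskip
\noindent{\bf Step 1: The separations.}
Let $\bar u$ be the mean of the $u_i$. Let $\Delta\subset P$ be a closed disk whose boundary lies in $\Omega\setminus Z$, and let $U$ solve the minimal surface equation in $\Delta$ with boundary values $\bar u$. Then $U\to0$ smoothly in $\Delta$, and for large $j$,
\begin{equation}\label{eq:trap}
|x_3-U(y)|\le\max_{\p\Delta}(u_Q-u_1)\quad\text{on }\ \spt V_j\cap(\Delta\times[-1,1]).
\end{equation}
Indeed, the support is close to $P$, and \eqref{eq:trap} holds over $\p\Delta$. If it failed inside, a vertical translate of the graph of $U$ by more than the right side would touch the support from one side. By Lemma B the whole translate would lie in the support, which is impossible over $\p\Delta$.

Since $\log K>\pi$, we can choose $r_0<3/2$ close to $1$ so that the circle $r=r_0$ misses $Z$ and
$$
q:=\frac{\pi}{\log K\,\cos(\pi\log r_0/\log K)}<1 .
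$$
Let $\delta=\delta_j$ be the maximum of $u_Q-u_1$ on this circle, so that $0<\delta\to0$. For $i>k$, the quotient $(u_i-u_k)/\delta$ tends to a nonnegative harmonic function $d_{ik}$, and $d_{Q1}>0$. Applying \eqref{eq:trap} to small disks about the points of $Z\cap P$, we see that $d_{ik}$ is bounded near them. Hence it is harmonic in the whole annulus $P\cap\Omega$.

In the variables $(\log r,\theta)$, $d_{ik}$ lifts to a strip of width $\log K$. By the Schwarz--Pick lemma, the logarithmic gradient of a positive harmonic function is at most the hyperbolic density of the strip. Therefore
\begin{equation}\label{eq:pick}
|\p_\theta d_{ik}|\le q\,d_{ik}\qquad(r=r_0).
\end{equation}

From now on take $\Delta=\{r\le r_0\}$, and put $u_0=U-U(0)$. Since $0\in\spt V_j$, \eqref{eq:trap} gives $|U(0)|\le\delta$. The functions $(u_i-u_0)/\delta$ are thus bounded, and their values on $\p\Delta$ converge smoothly. By Schauder estimates they converge in $C^2$ to functions $v_i$ on a closed annulus $\{r_2\le r\le r_0\}$ which misses $Z$. We have $v_i-v_k=d_{ik}$, and $\sum v_i$ is constant on $\p\Delta$. So on $\p\Delta$, \eqref{eq:pick} gives
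$$
\sum_i(\p_\theta v_i)^2=\frac1Q\sum_{i>k}(\p_\theta d_{ik})^2\le\frac{q^2}Q\sum_{i>k}d_{ik}^2\le q^2\sum_iv_i^2 .
$$
The last sum is positive. By continuity there is $r_1\in(r_2,r_0)$ with
\begin{equation}\label{eq:neg}
\sum_i\int_{r=r_1}\big((\p_\theta v_i)^2-v_i^2\big)\,d\theta<0 .
\end{equation}
We shall contradict this using the density at the origin. The size of $u_0$ may be much larger than $\delta$, so the monotonicity formula has to be adapted to the graph of $u_0$.

\medskip
\noindent{\bf Step 2: A vector field.}
The graph $\Sigma$ of $u_0$ is minimal and passes through $0$. Parametrize it by a linear function $w$ of $y$, tending to $y$ as $j\to\infty$, for which the metric of $\Sigma$ at $0$ is $|dw|^2$. Let $z$ be the signed distance to $\Sigma$. We work in the coordinates $\xi=(w,z)$, near the cylinder
$$
\mathcal C=\{|w|\le r_1,\ |z|\le1/2\},
$$
and put $\rho=|\xi|<2$. The Euclidean metric takes the form $g=g_{ab}\,dw^adw^b+dz^2$, with $a,b\in\{1,2\}$. Since $\Sigma$ is minimal,
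$$
\sqrt{\det g}=J(w)\big(1+k(w)z^2\big),
$$
where $k$ is the Gauss curvature of $\Sigma$ and $J(0)=1$. There are numbers $\beta=\beta_j\to0$ such that
\begin{equation}\label{eq:metric}
|g_{ab}-\delta_{ab}|\le\beta\rho,\qquad|Dg_{ab}|+|DJ|+|k|+|Dk|\le\beta .
\end{equation}

Fix $0<\e\le1/4$, and define
$$
Y=\frac{\xi}{\rho^2}+\e\Big(\frac{2z^2\xi}{\rho^3}+\frac z\rho\,\p_z\Big),\qquad X=\frac YJ .
$$
We claim that for large $j$, the divergence of $X$ along every $2$-plane, computed in the metric $g$, is nonnegative in $\mathcal C\setminus\{0\}$.

First use the metric $|d\xi|^2$. For a unit vector $n=(n',n_3)$, write $\tau=|n'|$ and $\nu=n\cdot\xi/\rho$, and let $\dv_n$ be the divergence along $n^\perp$. Then
\begin{gather*}
\dv_n\frac{\xi}{\rho^2}=\frac{2\nu^2}{\rho^2},\qquad
\dv_n\frac{z^2\xi}{\rho^3}=\frac{z^2(1+3\nu^2)}{\rho^3}-\frac{2zn_3\nu}{\rho^2}\ge\frac{z^2}{2\rho^3}-\frac{2\nu^2}{\rho},\\
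\dv_n\Big(\frac z\rho\,\p_z\Big)\ge\frac{\tau^2}\rho-\frac{|z|\tau}{\rho^2}\ge\frac{\tau^2}{2\rho}-\frac{z^2}{2\rho^3}.
\end{gather*}
Since $4\e\rho\le2$, these give
\begin{equation}\label{eq:flat}
\dv_nY\ge\frac\e2\,\mathcal E,\qquad\text{where }\ \mathcal E=\frac{\tau^2}\rho+\frac{z^2}{\rho^3}.
\end{equation}

Now let $S$ be a plane with $g$-unit normal $N=(N',N^3)$. Take $n'=(g_{ab})^{1/2}N'$ and $n_3=N^3$, so that $N'=n'+O(\beta\rho\tau)$. We have
\begin{equation}\label{eq:div}
\dv_SX=\frac{\p_i(\sqrt{\det g}\,X^i)}{\sqrt{\det g}}-\frac12X^i\p_ig_{ab}\,N^aN^b-g_{im}\,\p_lX^m\,N^iN^l .
\end{equation}
The definition of $Y$ shows that
$$
|Y|\le\frac C\rho,\quad|DY|\le\frac C{\rho^2},\quad|Y^3|\le\frac{C|z|}{\rho^2},\quad|\p_zY^a|+|\p_aY^3|\le\frac{C|z|}{\rho^3}.
$$
Multiply \eqref{eq:div} by $J$ and use \eqref{eq:metric}. The first term becomes $\p_iY^i+O(\beta z^2/\rho^2)$, and the second is $O(\beta\tau^2/\rho)$. We compare the third, summand by summand, with $\p_lY^mn_mn_l$. For $l=m=3$ there is no error, because $J$ does not depend on $z$. If exactly one of $l,m$ is $3$, the error is $O(\beta\tau|z|/\rho^2)$. If neither is, it is $O(\beta\tau^2/\rho)$. Thus
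$$
J\dv_SX=\dv_nY+O(\beta\mathcal E),
$$
and the claim follows from \eqref{eq:flat}.

\medskip
\noindent{\bf Step 3: The flux.}
The support of $V_j$ meets $\p\mathcal C$ only where $|w|=r_1$. Near there it consists of $Q$ graphs $z=z_i(w)$, and $z_i/\delta\to v_i$ in $C^1$. Let $\Phi_i$ be the outward conormal flux of $X$ across the $i$th boundary curve.

Near the origin $X=x/|x|^2+O(1)$. Apply the first variation formula in $\mathcal C$ to $X$, cut off radially in $B_t$, and let $t\to0$. By the monotonicity formula the cutoff term tends to $2\pi\Theta$. Step 2 therefore gives
\begin{equation}\label{eq:flux}
\sum_i\Phi_i\ge2\pi Q .
\end{equation}

On a graph $z=z(w)$ put $W^2=1+g^{ab}\p_az\,\p_bz$. The area element is $J(1+kz^2)W\,dw$, and the flux across $|w|=r$ is
$$
\int_0^{2\pi}\Big(Y^a+\frac{Y^3-Y^c\p_cz}{W^2}\,g^{ab}\p_bz\Big)w^a\,(1+kz^2)\,W\,d\theta .
$$
When $z=O(\delta)$ in $C^1$, the integrand is
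$$
1-\frac{z^2}{r^2}+\frac{|Dz|^2}2+\frac{z\,\p_rz}r-(\p_rz)^2+O(\e\delta^2)+o(\delta^2).
$$
Hence
\begin{multline*}
\Phi_i=2\pi+\frac{\delta^2}{2r_1^2}\int_{r=r_1}\Big((\p_\theta v_i)^2-v_i^2-(r\p_rv_i-v_i)^2\Big)d\theta\\
+O(\e\delta^2)+o(\delta^2).
\end{multline*}
We insert this in \eqref{eq:flux}, divide by $\delta^2$, and let first $j\to\infty$ and then $\e\to0$. The result contradicts \eqref{eq:neg}.
\end{proof}

\section{Proof of Theorem \ref{thm:cone}}

Again we suppose that $\Theta>1$. We shall define numbers $L_j\ge0$ such that $e^{-L_j}$ measures the relative separation of the sheets at scale $2^{-j}$. They decrease across scales of bounded total curvature, and their increase across the other scales is too small to compensate.

Fix $\omega<\omega_1<\omega_2<\omega_3<\pi/2$, and put
\begin{gather*}
R=\{1<|x|<2,\ \alpha>\omega_3\},\qquad R'=\{1/4<|x|<4,\ \alpha>\omega_2\},\\
R''=\{1/8<|x|<8,\ \alpha>\omega_1\}.
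\end{gather*}
The constants $c$ and $C$ below are positive and depend only on these angles and on $\Lambda$. We write $|E|$ for area. For $j\ge6$ let
$$
M_j=2^jM,\qquad N_j=1+\int_{M_j\cap R''}|A|^2 .
$$
By Lemma \ref{lem:GB} and a covering of $R''$, we have $N_j\le C(1+g_j)$, where $g_j$ is the genus of $M\cap\{2^{-j-4}<|x|<2^{-j+4}\}$. These shells are disjoint when their indices differ by at least $8$. So \eqref{eq:log} yields a constant $K_0$ such that
\begin{equation}\label{eq:sum}
N_6+\dots+N_n\le K_0\,n\quad\text{for infinitely many }n .
\end{equation}

For $p\in M$, let $s(p)$ be the supremum of the radii $\rho$ such that $B_\rho(p)\subset B\setminus C_\omega$ and $|A|\le1/\rho$ on $M\cap B_\rho(p)$. This function is $1$-Lipschitz, and $0<s(p)\le|p|$. Write $D_\rho(p)$ for an open intrinsic disk, and put
$$
\sigma(p)=\dist\big(p,\,M\setminus D_{s(p)/10}(p)\big),
$$
the distance being Euclidean. Then $0<\sigma\le s/10$.

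\begin{lemma}\label{lem:f}
There are an absolute constant $C_1$ and a locally Lipschitz function $f\ge0$ on $M$ such that
\begin{equation}\label{eq:f}
\log\frac{|p|}{\sigma(p)}-C_1\le f(p)\le\log\frac{|p|}{\sigma(p)},\qquad|\nabla f|\le\frac{C_1}s .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\sigma(q)\le C_0\,\sigma(p)$ for $q\in D_{s(p)/20}(p)$, with $C_0$ absolute. Scale so that $s(p)=1$. Since $\sigma(q)\le1$, we may assume that $\sigma(p)$ is less than a small absolute constant. Let $p'$ realize $\sigma(p)$. A geodesic of length $t\le1$ from $p$ ends at Euclidean distance at least $\sin t$ from $p$. Hence $p'\notin D_1(p)$, and the disks $D_{1/4}(p)$ and $D_{1/4}(p')$ are disjoint.

Both disks have $|A|\le1$, and their centers are close. Since they do not cross, their tangent planes at the centers are nearly parallel. Each therefore contains a graph with gradient at most $1$ over the disk of radius $1/8$ about $p$ in $T_pM$. The separation of these graphs is a positive solution of a uniformly elliptic equation, and is at most $2\sigma(p)$ at the center. By Harnack's inequality it is at most $C_0\,\sigma(p)$ at $q$. As $D_{s(q)/10}(q)\subset D_{1/4}(p)$, this bounds $\sigma(q)$.

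Let $\ell$ be the distance on $M$ obtained by dividing the length element by $s$, and let $h(p)=\log(|p|/\sigma(p))>0$. If $\ell(p,q)\le1/30$, the estimate just proved applies to $p$ and $q$ in either order. Consequently $|h(p)-h(q)|\le C_1(1+\ell(p,q))$ for all $p$ and $q$. The function
$$
f(p)=\inf_q\big(h(q)+C_1\ell(p,q)\big)
$$
has the required properties.
\end{proof}

The inequalities \eqref{eq:f} are invariant under dilation, and we keep the letters $s$, $\sigma$ and $f$ for the corresponding functions on $M_j$. Choose $\rho_0<1/2$ so that $B_{\rho_0}(x)\subset R$ whenever $|x|=3/2$ and $\alpha(x)\ge\pi/2$. Put $\vartheta=\rho_0^2$, and define
$$
L_j=\min\big\{t\ge0:\ |M_j\cap R\cap\{f>t\}|\le\vartheta\big\}.
$$

\begin{lemma}\label{lem:any}
For all large $j$, we have $L_{j+1}\le L_j+C_2\sqrt{N_j}$, where $C_2$ is independent of $j$.
\end{lemma}

\begin{proof}
Let $t$ be small compared with $\dist(R',\p R'')$. If $p\in M_j\cap R'$ and $s(p)<t$, then $|A|\ge1/s(p)$ at some point within distance $s(p)$ of $p$. By Lemma C, the integral of $|A|^2$ over $B_{2t}(p)$ is at least $\e_0$. A maximal $4t$-separated set of such points thus has at most $N_j/\e_0$ elements. With \eqref{eq:area} this gives
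$$
|M_j\cap R'\cap\{s<t\}|\le C\min(1,N_jt^2),
$$
and the same bound is trivial for larger $t$. Integrating it and using \eqref{eq:f}, we obtain
\begin{equation}\label{eq:grad}
\int_{M_j\cap R'}|\nabla f|\le C\sqrt{N_j}.
\end{equation}

We claim that there is $\eta>0$ with the following property for all large $j$. If $E\subset M_j\cap R'$ has perimeter at most $\eta$ in $M_j\cap R'$, and $|E\cap R|\le\vartheta$, then $|E\cap\frac12R|\le\vartheta/4$.

If not, there are counterexamples $E_j$, with $j\to\infty$ and perimeters tending to $0$. Since $M_j$ is minimal, the first variation of $E_j$ in $R'$ is bounded by its perimeter. By Lemma A, a subsequence converges to a stationary integral varifold $W$ in $R'$, with $W\ne0$ and $\|W\|(R)\le\vartheta$. We may assume that $W\le T$ for a tangent cone $T$ of $V$, so the position vector is tangent to $W$ almost everywhere. The field $\varphi(|x|)\psi(x/|x|)\,x$ then has divergence $(2\varphi+|x|\varphi')\psi$ along $W$. It follows that $\|W\|$ is the product of $|x|\,d|x|$ with a measure on the sphere, so that $\spt W$ is the intersection of a cone with $R'$.

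The maximum of $\alpha$ on $\spt W$ is at least $\pi/2$, by Lemma B applied to the circular cones about $e$. So $\spt W$ contains a point with $|x|=3/2$ and $\alpha\ge\pi/2$. Monotonicity at this point gives $\|W\|(R)\ge\pi\rho_0^2>\vartheta$, a contradiction. This proves the claim.

By \eqref{eq:grad} and the coarea formula, there is $t$ between $L_j$ and $L_j+2C\sqrt{N_j}/\eta$ for which $\{f>t\}$ has perimeter at most $\eta$ in $M_j\cap R'$. The claim applies to this set. After dilation by $2$, it says that $L_{j+1}\le t$.
\end{proof}

\begin{lemma}\label{lem:good}
There is an integer $m\ge1$ with the following property. For every $G$, if $j$ is large enough and $N_j+\dots+N_{j+m}\le G$, then $L_{j+m}\le L_j-1$.
\end{lemma}

\begin{proof}
Let $\lambda=2\pi-2\omega_3$ and $\kappa=\pi/\lambda$, so that $1/2<\kappa<1$. Fix $m$ and $G$, and take any sequence of indices $j\to\infty$ satisfying the hypothesis. We shall show that along a subsequence
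\begin{equation}\label{eq:drop}
L_{j+m}\le L_j-(1-\kappa)\,m\log2+C .
\end{equation}
Since $C$ depends neither on $m$, nor on $G$, nor on the sequence, the lemma follows on taking $m$ large.

Apply Lemma \ref{lem:plane} to $M_j$ in $\Omega=\{2^{-m-3}<|x|<8,\ \alpha>\omega_1\}$. We obtain a plane $P$ and sheets \eqref{eq:sheets}, with $Q=\Theta\ge2$. Since $P$ meets $C_{\omega_3}$ in a sector of opening at most $2\omega_3$, we may choose $\theta$ so that $\alpha>\omega_3$ for $|\theta|<\lambda/2$. Let $H$ be the closure of $P\cap R$. It is an annulus or an annular sector, of area greater than $3\pi/2$. The mean value inequality, applied along a chain of disks in $P\cap R''$, shows that
\begin{equation}\label{eq:harnack}
\inf_Hv\ge c\int_Hv
\end{equation}
for every nonnegative superharmonic function $v$ in $P\cap R''$.

Let $d=u_{i+1}-u_i$ be one of the gaps, and let $p=(y,u_i(y))$. A chord from $p$ to a point of $D_{s(p)/10}(p)$ makes an angle at most $1/10$ with $T_pM_j$, which is nearly horizontal. So the point of the next sheet above $p$ is not in this disk, and $d(y)\ge\sigma(p)$. By \eqref{eq:f} and the definition of $L_j$, on any compact subset of $(P\cap R)\setminus Z$ and for large $j$,
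\begin{equation}\label{eq:outer}
e^{L_j}d\ge e^{-C_1}\quad\text{outside a set of area at most }\vartheta .
\end{equation}
Since $d\to0$, it follows that $L_j\to\infty$.

We may assume that $e^{L_j}d$ tends to a limit $v$, which is either $+\infty$ or a nonnegative harmonic function off $Z$. We claim that
\begin{equation}\label{eq:inner}
v\ge c\,2^{-\kappa m}\quad\text{on }2^{-m}H\setminus Z.
\end{equation}
Only the second case needs proof. There $v$ extends superharmonically across $Z$, and \eqref{eq:outer} and \eqref{eq:harnack} give $v\ge c$ on $H$. Put $a=2^{-m-2}$. The minimum principle in $\{a<r<1,\ |\theta|<\lambda/2\}$ gives
$$
v\ge c\,(r^\kappa-a^{2\kappa}r^{-\kappa})\cos\kappa\theta .
$$
Thus $v\ge c\,2^{-\kappa m}$ where $2^{-m}\le r\le2^{1-m}$ and $|\theta|\le\lambda/4$. Now \eqref{eq:harnack}, applied to $v(2^{-m}y)$, proves \eqref{eq:inner}. We do this for each of the $Q-1$ gaps.

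By \eqref{eq:area}, we can remove from $M_j\cap2^{-m}R$ fixed balls about the points of $Z$, losing area less than $4^{-m}\vartheta$. There is $b>0$, independent of $j$, such that at each remaining point $p=(y,x_3)$ we have $s(p)\ge b$, and $M_j\cap B_b(p)$ lies in the $Q$ graphs. A point of the graph through $p$ which is within distance $b/20$ of $p$ belongs to $D_{s(p)/10}(p)$. The distance from $p$ to any other graph is at least half the smallest gap at $y$. Since $L_j\to\infty$, \eqref{eq:inner} shows that for large $j$,
$$
\sigma(p)\ge c\,2^{-\kappa m}e^{-L_j}
$$
at all remaining points. As $|p|<2^{1-m}$, \eqref{eq:f} bounds $f(p)$ by the right side of \eqref{eq:drop}. Dilation by $2^m$ now gives \eqref{eq:drop}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:cone}]
Take $m$ from Lemma \ref{lem:good}, put $C_3=C_2m+1$, and choose $G\ge1$ so large that $2C_3K_0/\sqrt G\le1/(2m)$. Let $S_j=N_j+\dots+N_{j+m}$. For all $j$ beyond some $j_1$ we have
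$$
L_{j+m}-L_j\le-1+\frac{C_3S_j}{\sqrt G}.
$$
If $S_j\le G$, this follows from Lemma \ref{lem:good}. If $S_j>G$, it follows from Lemma \ref{lem:any}, because $1\le\sqrt{S_j}\le S_j/\sqrt G$.

Let $n$ be as in \eqref{eq:sum}, and sum this inequality over $j=j_1,\,j_1+m,\,j_1+2m,\dots$ with $j+m\le n$. Each $N_i$ occurs at most twice. Since the $L_j$ are nonnegative, we obtain
$$
0\le L_{j_1}-\Big\lfloor\frac{n-j_1}m\Big\rfloor+\frac n{2m},
$$
which is false for large $n$. Hence $\Theta=1$, and the theorem follows from Lemma A.
\end{proof}

\end{document}
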